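\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\CC{\mathcal C}
\def\EL{\mathcal L}
\def\one{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Av}{Av}

\title[The local limit theorem with divergence-free drift]{On the local limit theorem for random walks with divergence-free drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much integrability of the stream tensor $h$ is needed for the quenched local limit theorem, for random walks in stationary ergodic doubly stochastic environments on $\ZZ^d$. The condition $\EE\,|h|^{d-1}\log^\beta(2+|h|)<\infty$ is sufficient if and only if $\beta>1$ when $d=3$, and if and only if $\beta>d-1$ when $d\ge4$. In particular, the $H_{-1}$ condition is not sufficient in these dimensions. In dimension two we prove that it is.
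\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the pointwise long time behavior of a random walk carried by a steady incompressible random flow. We ask when its transition probabilities are uniformly close to a Gaussian. In each dimension $d\ge3$ we find the critical moment of the stream tensor for this property, including the exact power of the logarithm. In dimension two we show that square integrability is enough.

Such walks are the standard lattice model for a particle diffusing in a turbulent fluid. Let $d\ge2$ and let $X_t$ be the continuous time walk on $\ZZ^d$ which jumps from $x$ to a neighbor $y\sim x$ at rate $c(x,y)$. We always assume that
\begin{equation}\label{e:rates}
0\le c(x,y)\le\Lambda,\qquad c(x,y)+c(y,x)\ge2,\qquad \sum_{y\sim x}c(x,y)=\sum_{y\sim x}c(y,x).
\end{equation}
The last condition says that the walk is \emph{doubly stochastic}, or equivalently, that the drift $b(x,y)=\frac12(c(x,y)-c(y,x))$ is divergence-free. A \emph{stream tensor} is a field of antisymmetric matrices $h(x)$ such that
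\begin{equation}\label{e:stream}
b(x,x+e_i)=\sum_{j=1}^d\big(h_{ij}(x)-h_{ij}(x-e_j)\big).
\end{equation}
By a \emph{random environment} we mean a random pair $(c,h)$ which satisfies \eqref{e:rates}--\eqref{e:stream} with a deterministic $\Lambda$, and is stationary and ergodic under the shifts of $\ZZ^d$. We write $\EE$ for its expectation and $\EE f(h)$ for $\EE f(h(0))$. The existence of a stationary stream tensor with $\EE|h|^2<\infty$ is known as the $H_{-1}$ \emph{condition}.

For fixed rates, let $P_x$ and $E_x$ refer to the walk started at $x$, and let $p_t(x,y)=P_x(X_t=y)$. Given a positive definite matrix $\Sigma$, let $g_t$ be the centered Gaussian density with covariance $t\Sigma$, and $g=g_1$. The \emph{central limit theorem} (CLT) holds if the law of $X_t/\sqrt t$ under $P_0$ converges weakly to $g(z)\dd z$. The \emph{local limit theorem} is the stronger statement
\begin{equation}\label{e:LLT}
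\lim_{t\to\infty}\ \sup_{x\in\ZZ^d}\big|t^{d/2}p_t(0,x)-g(x/\sqrt t)\big|=0.
\end{equation}
Either is called \emph{quenched} if it holds for almost every realization of a random environment.

The CLT has a long history; see Oelschl\"ager \cite{Oe} for diffusions and Deuschel and K\"osters \cite{DK} for walks built from cycles of bounded length. Kozma and T\'oth \cite{KT} proved that under the $H_{-1}$ condition it holds in probability with respect to the environment (see also \cite{To26}). T\'oth \cite{To} obtained the quenched CLT when $\EE|h|^{2+\eps}<\infty$ for some $\eps>0$.

Quenched local limit theorems have been studied mostly for reversible walks and diffusions, where they are known under moment conditions on the coefficients \cite{BH,ADS,CD,BS22}. The usual proof combines the CLT with a continuity estimate for the heat kernel \cite{BH,CH}. For a divergence-free drift with bounded stream tensor, such estimates go back to Osada \cite{Os}. A moment bound, however, only controls the rescaled tensor $h(n\,\cdot)$ in $L^p_{\rm loc}$ for some $p<\infty$. This is a supercritical space, and supercritical drifts can destroy continuity \cite{SSSZ,SVZ}. Some regularity survives. Fehrman \cite{Fe} proved large-scale elliptic regularity for diffusions when $h$ has a moment of order $\max\{d,2+\eps\}$. Bella and Sch\"affner \cite{BS21} proved local boundedness and a single-scale Harnack inequality for a class of elliptic equations which allows $h\in L^p$ with $p>d-1$. Albritton and Dong \cite{AD} obtained parabolic results of this kind, and showed that local boundedness fails at the endpoint exponent. To our knowledge, \eqref{e:LLT} has not been established for unbounded stream tensors under any moment condition.

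We settle this question on the scale of the functions
\[
\Psi_\beta(s)=s^{d-1}\log^\beta(2+s).
\]
The critical value of $\beta$ is
\[
\beta_d=\begin{cases}1&\text{if }d=3,\\ d-1&\text{if }d\ge4.\end{cases}
\]
We begin with the negative result.

\begin{theorem}[\bf Case $d\ge3$: critical integrability]\label{t:counter}
For each $d\ge3$ there is a random environment with $\frac12\le c\le\frac32$ and $\EE\Psi_{\beta_d}(|h|)<\infty$ such that, almost surely, \eqref{e:LLT} fails for every $\Sigma$. It fails even if the supremum is restricted to $|x|_\infty\le11\sqrt t$.
\end{theorem}

These environments satisfy the $H_{-1}$ condition, and for $d\ge4$ they satisfy the quenched CLT by \cite{To}. Any larger power of the logarithm rules out such examples.

\begin{theorem}[\bf Case $d\ge3$: above the critical integrability]\label{t:main}
Let $d\ge3$ and consider a random environment with $\EE\Psi_\beta(|h|)<\infty$ for some $\beta>\beta_d$. Then \eqref{e:LLT} holds almost surely, with a deterministic positive definite $\Sigma$.
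\end{theorem}

Thus for $d\ge3$ the bound $\EE|h|^p<\infty$ implies the quenched local limit theorem if and only if $p>d-1$. This is the exponent that one would expect from \cite{BS21,AD}. The logarithmic scale shows a difference between $d=3$ and $d\ge4$ which the exponent does not see. Theorem~\ref{t:main} applies, for example, to the randomly oriented Manhattan lattice in dimension $d\ge4$ (Remark~\ref{r:manhattan}).

In the plane there is no gap between the two limit theorems.

\begin{theorem}[\bf Case $d=2$]\label{t:plane}
Let $d=2$.
\begin{enumerate}
\item[(i)] For any fixed rates satisfying \eqref{e:rates}, the CLT implies \eqref{e:LLT}.
\item[(ii)] In a random environment with $\EE|h|^2<\infty$, \eqref{e:LLT} holds almost surely, with a deterministic positive definite $\Sigma$.
\end{enumerate}
\end{theorem}

We do not use Harnack inequalities. For Theorem~\ref{t:plane} we use a lattice version of an argument of Silvestre, Vicol, and Zlato\v s \cite{SVZ}, in which Nash's bound gives an approximate maximum principle at a fixed time, and Lebesgue's lemma \cite{Le,SSSZ} turns it into a modulus of continuity. That argument needs a bound on the time derivative, which is not available here; we replace it by a consequence of the CLT. For Theorem~\ref{t:main} we estimate exit probabilities by the flux of a Green function through hyperplanes. Gaining one dimension by slicing is a known device (see \cite{BS21} and the history in \cite{AD}). The exact logarithm comes from discarding a different set of slices for each level of the Green function and each level of $h$.

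Section~\ref{sec:idea} collects the basic bounds and explains informally where $\beta_d$ comes from. Theorem~\ref{t:counter} is proved in Section~\ref{sec:counter}. Section~\ref{sec:energy} contains the steps common to both positive results, and the proofs of Theorems~\ref{t:main} and~\ref{t:plane} are completed in Sections~\ref{sec:high} and~\ref{sec:plane}.

\section{Thin jets as the obstruction to the local limit theorem}\label{sec:idea}

Let $B_r(x)=\{y\in\ZZ^d:|y-x|_\infty\le r\}$ and $B_r=B_r(0)$, and let $\tau_A$ be the exit time of the walk from a set $A$. We put
\[
m=d-1,\qquad Lf(x)=\sum_{y\sim x}c(x,y)(f(y)-f(x)),\qquad \|\nabla f\|_2^2=\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2.
\]
The \emph{reversed walk} has rates $c^*(x,y)=c(y,x)$, and we mark its objects with a star. It satisfies \eqref{e:rates} and has stream tensor $-h$. Its generator $L^*$ is the adjoint of $L$ in $\ell^2$, so that $p^*_t(x,y)=p_t(y,x)$ and $\partial_tp_t(0,\cdot)=L^*p_t(0,\cdot)$. Constants $C$ may depend on $d,\Lambda,\beta,\Sigma$. Two standard facts hold for both walks.

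\smallskip
\noindent{\bf Energy inequality:} For $f\in\ell^2$, double stochasticity gives
\begin{equation}\label{e:energy}
-\sum_xf(x)Lf(x)=\frac12\sum_x\sum_{y\sim x}c(x,y)(f(x)-f(y))^2\ge\|\nabla f\|_2^2.
\end{equation}

\noindent{\bf Nash's bound \cite{Na}:} For all $t>0$ and $x,y\in\ZZ^d$,
\begin{equation}\label{e:nash}
p_t(x,y)+\|p_t(x,\cdot)\|_2^2+\int_t^\infty\|\nabla p_s(x,\cdot)\|_2^2\dd s\le Ct^{-d/2}.
\end{equation}
Indeed, $N(t)=\|p_t(x,\cdot)\|_2^2$ satisfies $N'\le-2\|\nabla p_t(x,\cdot)\|_2^2\le-C^{-1}N^{1+2/d}$, by \eqref{e:energy} and Nash's inequality $\|f\|_2^{2+4/d}\le C\|\nabla f\|_2^2\|f\|_1^{4/d}$. This bounds the last two terms, and $p_{2t}(x,y)\le\|p_t(x,\cdot)\|_2\|p_t^*(y,\cdot)\|_2$.

\smallskip
If $A$ is finite, then \eqref{e:nash} gives $P_x(X_t\in A)\le\frac12$ for $t=C|A|^{2/d}$ and all $x$. By the Markov property,
\begin{equation}\label{e:exit}
E_x\tau_A\le C|A|^{2/d}.
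\end{equation}

The rest of this section is heuristic and is not used in the proofs. The value $p_{n^2}(0,x)$ is an average of earlier values along the reversed walk started at $x$. So \eqref{e:LLT} fails if from even one point $x$ of size $n$ this walk is carried a distance $n$, in a suitable direction, in time $o(n^2)$. After rescaling, we are looking for a flow which carries a Brownian particle a unit distance almost instantly, and whose cost $\int\Psi_\beta(|h|)$ is small.

Consider a jet of radius $w_i$ and length $\ell_i$ in which $|h|\approx2^i$. Its speed is about $2^i/w_i$ and the particle stays in it for a time $w_i^2$, so it moves the particle by $\delta_i=2^iw_i$. It costs $\delta_i^m\,i^\beta\ell_i$. We may use many such jets, with $\sum\delta_i=1$, in one of two ways.

If the jets are nested inside each other, then $\ell_i=1$. The total cost $\sum\delta_i^mi^\beta$ can be made arbitrarily small exactly when $\beta\le m-1$. If they are placed end to end, with the thinnest first, then $\ell_i=\delta_i$. Now the cost is $\sum\delta_i^{m+1}i^\beta$, which can be made small exactly when $\beta\le m$. In the second arrangement each jet has to draw in the particle from the previous one, so the flux $\delta_iw_i^{m-2}$ should grow quickly along the chain. This happens for $m\ge3$ but not for $m=2$, which gives $\beta_3=1$ and $\beta_d=d-1$ for $d\ge4$.

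\section{Counterexamples with critical integrability}\label{sec:counter}

We first construct one jet in the continuum, and then place copies of it in the lattice at widely separated scales. In the next lemma, points of $\RR^d$ are written as $(x,y)\in\RR\times\RR^m$.

\begin{lemma}[\bf A cheap jet]\label{l:jet}
Let $d\ge3$ and $\eps>0$. There is a smooth field $F$ of antisymmetric matrices, compactly supported in $(-2,2)\times(-\eps,\eps)^m$, such that $\int\Psi_{\beta_d}(|F|)\le\eps$ and the following holds. The diffusion with generator
\[
\EL=\Delta+u\cdot\nabla,\qquad u_i=\sum_j\partial_jF_{ij},
\]
started at the origin, reaches $\{x=1\}$ before leaving $(-1,1]\times(-\eps,\eps)^m$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
We take $F_{1,1+l}=-F_{1+l,1}=f_l$ for some $f:\RR^d\to\RR^m$, and let all other entries vanish. Then $u=(\operatorname{div}_yf,-\partial_xf)$. Fix a smooth $\zeta:\RR\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[3/2,\infty)$. Let $S$ be a large parameter.

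\smallskip
\noindent\emph{The case $d=3$.} We use a shear flow. Let $w=\exp(-e^S)$ and
\[
\psi(y)=2-2\zeta\big(S^{-1}\log\log(1/|y|)\big)\qquad\text{for }0<|y|\le w,
\]
with $\psi(0)=2$ and $\psi=0$ for $|y|>w$. This function is smooth, and
\[
I:=\int|\nabla\psi|^2\log\frac1{|y|}\dd y\le\frac C{S^2}\int_{\{S\le\log\log(1/r)\le3S/2\}}\frac{\dd r}{r\log(1/r)}\le\frac CS.
\]
Let $f=-\zeta(|x|)\nabla\psi(y)$. On its support we have $2+|F|\le C/|y|$, and so $\int\Psi_1(|F|)\le CI$.

In $\CC=\{|x|\le1,\ |y|\le w\}$ we have $u=(-\Delta\psi,0)$. Hence, up to the exit time $\tau$ from $\CC$, the component $y$ is a Brownian motion with generator $\Delta$, and $M=x+\psi(y)$ is a martingale with $M_0=2$. Using the Green function $\frac1{2\pi}\log(1/|y|)$ of the unit disc, we get
\[
E(M_\tau-2)^2=2E\int_0^\tau(1+|\nabla\psi|^2)\dd t\le w^2+I.
\]
On $\{x=-1\}$ and on the lateral boundary of $\CC$ we have $M\le1$. The probability of exiting there is therefore at most $w^2+I$. Taking $S$ large finishes this case.

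\smallskip
\noindent\emph{The case $d\ge4$.} Now the jet has the shape of a horn. For $|x|\le2$ let
\[
q(x)=\exp\big(e^{S(3-x)}\big),\qquad \kappa=-q'=Sq\log q,\qquad a=e^{2q},\qquad w=\frac4{\sqrt{Sqa}},
\]
and put
\[
f(x,y)=\frac{a(x)}m\,y\ \zeta\Big(\frac{|y|}{w(x)}\Big)\zeta(|x|).
\]
Note that $q\to\infty$ and $w\to0$ uniformly as $S\to\infty$. The field $F$ is supported in $\{|y|\le2w\}$ and satisfies $|F|\le Caw\le Ce^q$. Since $\beta_d=m$,
\[
\int\Psi_{\beta_d}(|F|)\le C\int_{-2}^2(aw)^mq^mw^m\dd x\le CS^{-m}.
\]

In $\CC=\{|x|\le1,\ |y|\le w(x)\}$ we have $u=(a,\,2\kappa ay/m)$. As in \cite{SVZ}, we use a barrier which is rescaled along the flow and whose loss is summable over the scales. Let
\[
\rho=\kappa a|y|^2,\qquad V=\frac\rho8-2\log q.
\]
Then $\rho\le16\log q$ in $\CC$, and $V=0$ where $|y|=w$. Since $\kappa$ is decreasing and $a'=-2\kappa a$,
\begin{equation}\label{e:entrain}
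u\cdot\nabla\rho\le\Big(-2+\frac4m\Big)\kappa a\rho\le-\frac23\kappa a\rho.
\end{equation}
This is the only place where $m\ge3$ is needed. We also have
\[
u\cdot\nabla\log q=-\frac{\kappa a}q,\qquad \Delta_yV=\frac m4\kappa a,\qquad |\nabla_yV|^2=\frac{\kappa a\rho}{16}.
\]
Because $S\le\log\log q$, the quantities $|\partial_xV|^2$, $|\partial_x^2V|$, and $|(1/q)''|$ are bounded in $\CC$ by a fixed power of $q$, whereas $a=e^{2q}$. So for large $S$ we have in $\CC$
\[
\EL e^V=e^V(\EL V+|\nabla V|^2)\le\frac{\kappa a}{q^2}\,e^{\rho/8}\Big(\frac m4+1-\frac\rho{48}\Big)\le C_0\frac{\kappa a}{q^2},
\qquad
\EL\frac1q\ge\frac{\kappa a}{2q^2},
\]
where $C_0$ depends only on $m$. Also $\EL e^{-S(x+1)}\le0$, because $a\ge S$. It follows that
\[
\phi=e^V+2C_0\Big(\frac1{q(1)}-\frac1{q(x)}\Big)+e^{-S(x+1)}
\]
satisfies $\phi\ge0$ and $\EL\phi\le0$ in $\CC$. Moreover, $\phi\ge1$ on $\{x=-1\}$ and on the lateral boundary of $\CC$. By optional stopping, the probability of exiting there is at most
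\[
\phi(0,0)\le q(0)^{-2}+2C_0q(1)^{-1}+e^{-S}.
\]
This tends to zero as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
For $k\ge1$ let $F^k$ be given by Lemma~\ref{l:jet} with $\eps=\eps_k=2^{-k}$. For a large prime $N_k$ put $n_k=N_k/5$ and
\[
h^k(x)=-\tfrac12F^k(x/n_k),\qquad A_k=\ZZ^d\cap n_k\big((-1,\tfrac12)\times(-\eps_k,\eps_k)^m\big).
\]
Let $b^k$ be the drift given by \eqref{e:stream} for $h^k$, and consider the rates $1+b^k$. As $N_k\to\infty$ with $k$ fixed, we have $-2n_kb^k(x,x+e_i)-u_i(x/n_k)\to0$ uniformly. By the diffusion approximation theorem \cite[Section 7.4]{EK}, the rescaled reversed walk $X_{n_k^2t}/n_k$ started at $0$ then converges in law to the diffusion of Lemma~\ref{l:jet}. Any path uniformly close to a successful path in that lemma leaves $(-1,\frac12)\times(-\eps_k,\eps_k)^m$ through the face on which the first coordinate is $\frac12$. We can therefore choose the primes one after another so that $N_k\ge2^kN_{k-1}$, $\eps_kn_k\ge2$, $|b^k|\le\frac12$, and
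\begin{gather}
\sum_x\Psi_{\beta_d}(|h^k(x)|)\le2\eps_kn_k^d,\label{e:cost}\\
P_0^*\big(|X_{\tau_{A_k}}-\tfrac12n_ke_1|_\infty\le\eps_kn_k\big)\ge1-2\eps_k\qquad\text{for the rates }1+b^k.\label{e:carry}
\end{gather}

Let $U_k$ be independent and uniform on $\{0,\dots,N_k-1\}^d$. A \emph{box of generation $k$} is a set
\[
x+n_k\big([-2,2]\times[-\eps_k,\eps_k]^m\big)+[-1,1]^d\qquad\text{with center }x\in U_k+N_k\ZZ^d.
\]
Boxes of the same generation are disjoint. Call a box \emph{retained} if it meets no box of a later generation, so that all retained boxes are disjoint. Let $h$ be the sum of $h^k(\cdot-x)$ over the retained boxes, where $k$ is the generation and $x$ the center. Define $b$ by \eqref{e:stream} and let $c=1+b$. Then $\frac12\le c\le\frac32$. On the subset $x+A_k$ of a retained box, the reversed walk jumps as it does for the translate of $1+b^k$.

The pair $(c,h)$ is a factor of the translation action of $\ZZ^d$ on $\prod_k(\ZZ/N_k\ZZ)^d$ with Haar measure. This action is ergodic because the $N_k$ are distinct primes. So $(c,h)$ is a random environment, and \eqref{e:cost} gives $\EE\Psi_{\beta_d}(|h|)\le\sum_k2\eps_k<\infty$.

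The probability that a box of generation $k+1$ meets $[-3N_k,3N_k]^d$ is at most $C(\eps_{k+1}+N_k/N_{k+1})^m$, which is summable. By the Borel--Cantelli lemma, almost surely the boxes of generation $k$ centered at $U_k$ and at $U_k+N_ke_1$ are retained for all large $k$. Fix such a realization, and a subsequence along which $U_k/n_k\to z\in[0,5]^d$.

Suppose that \eqref{e:LLT} holds on $|x|_\infty\le11\sqrt t$ for some $\Sigma$. Let $x_k$ be either of the two centers and let $\sigma_k=\min\{\tau_{x_k+A_k},n_k^2/2\}$. The strong Markov property of the reversed walk gives
\[
n_k^d\,p_{n_k^2}(0,x_k)=E^*_{x_k}\Big[n_k^d\,p_{n_k^2-\sigma_k}(0,X_{\sigma_k})\Big].
\]
The integrand is bounded by \eqref{e:nash}. By \eqref{e:exit} we have $E^*_{x_k}\sigma_k\le C\eps_k^{2m/d}n_k^2$. Together with \eqref{e:carry}, this shows that $\sigma_k/n_k^2\to0$ and $(X_{\sigma_k}-x_k)/n_k\to\frac12e_1$ in probability. Passing to the limit for both choices of $x_k$, we find
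\[
g(z)=g(z+\tfrac12e_1)\qquad\text{and}\qquad g(z+5e_1)=g(z+\tfrac{11}2e_1).
\]
This is impossible, since $s\mapsto\log g(z+se_1)$ is strictly concave.
\end{proof}

\section{Energy estimates and harmonic coordinates}\label{sec:energy}

We turn to the positive results. The first lemma is deterministic. It shows that once the CLT is known, only the motion of the reversed walk over short times remains to be controlled.

\begin{lemma}[\bf Reduction to short times]\label{l:reduce}
Assume \eqref{e:rates} and the CLT. Then for $0<s<t$, as the real parameter $n$ tends to infinity,
\begin{gather}
n^{-d}\sum_x\big|n^dp_{n^2t}(0,x)-g_t(x/n)\big|^2\to0,\label{e:L2}\\
\sup_x\big|n^dp_{n^2t}(0,x)-E_x^*\,g_{t-s}(X_{n^2s}/n)\big|\to0.\label{e:short}
\end{gather}
\end{lemma}

\begin{proof}
Let $\theta_n(t,z)=n^dp_{n^2t}(0,\lfloor nz\rfloor)$. This is a probability density on $\RR^d$ bounded by $Ct^{-d/2}$. If $t_n\to t>0$, the CLT shows that the densities $\theta_n(t_n)$ are tight and converge to $g_t$ weakly in $L^2$.

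Fix $t>0$, $\delta\in(0,t/2)$, and any sequence $n\to\infty$. By \eqref{e:nash} there is $t_n\in[t-\delta,t]$ with $\|\nabla p_{n^2t_n}(0,\cdot)\|_2^2\le C_{t,\delta}\,n^{-d-2}$. Hence for all $v\in\RR^d$,
\[
\|\theta_n(t_n,\cdot+v)-\theta_n(t_n)\|_{L^2}\le C_{t,\delta}(|v|+1/n).
\]
Tightness and boundedness control the tails in $L^2$. By the Kolmogorov--Riesz theorem, along a subsequence we have $t_n\to t'$ and $\theta_n(t_n)\to g_{t'}$ strongly in $L^2$. The $L^2$ norms of $\theta_n$ and of $g_t$ are non-increasing in time, so
\[
\limsup_{n\to\infty}\|\theta_n(t)\|_{L^2}\le\|g_{t-\delta}\|_{L^2}.
\]
Letting $\delta\to0$, we see that the weak convergence $\theta_n(t)\to g_t$ is strong. This gives \eqref{e:L2}.

For \eqref{e:short}, write $p_{n^2t}(0,x)=\sum_yp_{n^2(t-s)}(0,y)\,p^*_{n^2s}(x,y)$. The claim follows from the Cauchy--Schwarz inequality, \eqref{e:L2} at time $t-s$, and the bound $\|p^*_{n^2s}(x,\cdot)\|_2\le Cs^{-d/4}n^{-d/2}$.
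\end{proof}

For $d\le3$ our hypotheses are weaker than those of the quenched CLT in \cite{To}. We will deduce the CLT from the following part of that paper, which needs only the $H_{-1}$ condition.

\begin{theorem}[{\bf T\'oth \cite[Proposition 2 and Corollary 1]{To}}]\label{t:toth}
Consider a random environment with $\EE|h|^2<\infty$. There is a random $\chi:\ZZ^d\to\RR^d$ with $\chi(0)=0$, whose increments are stationary, square integrable, mean zero functions of the environment, with the following property. Almost surely, $\Phi(x)=x+\chi(x)$ satisfies $L\Phi=0$, and the law of $\Phi(X_t)/\sqrt t$ under $P_0$ converges to a centered Gaussian with a deterministic positive definite covariance $\Sigma$.
\end{theorem}

The next lemma is standard (compare \cite{Bi,To}).

\begin{lemma}[\bf Tightness suffices]\label{l:tight}
In the setting of Theorem~\ref{t:toth}, almost surely
\begin{equation}\label{e:sublinear}
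\lim_{n\to\infty}n^{-d-2}\sum_{x\in B_n}|\chi(x)|^2=0.
\end{equation}
Moreover, the CLT holds for almost every realization in which the laws of $X_t/\sqrt t$ under $P_0$, for $t\ge1$, are tight.
\end{lemma}

\begin{proof}
Extend $\chi$ to $\RR^d$ by multilinear interpolation. By the ergodic theorem, the gradients of $\chi(n\,\cdot)/n$ converge to zero weakly in $L^2_{\rm loc}$. If $\bar\chi_n$ is the mean of $\chi$ over $B_n$, Rellich's theorem gives $\sum_{B_n}|\chi-\bar\chi_n|^2=o(n^{d+2})$. In particular $|\bar\chi_n-\bar\chi_{\lceil n/2\rceil}|=o(n)$. Summing over dyadic scales gives $\bar\chi_n=o(n)$, and \eqref{e:sublinear} follows. Next, for $\eps>0$ and $N\ge1$, \eqref{e:nash} yields
\[
P_0\big(|\chi(X_t)|>\eps\sqrt t\big)\le P_0\big(X_t\notin B_{N\sqrt t}\big)+C\eps^{-2}t^{-1-d/2}\sum_{B_{N\sqrt t}}|\chi|^2.
\]
Under tightness, we let $t\to\infty$ and then $N\to\infty$ to get $\chi(X_t)/\sqrt t\to0$ in probability.
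\end{proof}

\section{The local limit theorem in dimensions \texorpdfstring{$d\ge3$}{d>=3}}\label{sec:high}

The main step in the proof of Theorem~\ref{t:main} is the following deterministic estimate, which says that for $\beta>\beta_d$ there are no fast jets of bounded cost. We write $H=1+|h|$.

\begin{proposition}[\bf No fast exits]\label{p:exit}
Let $d\ge3$, $\beta>\beta_d$, and $K\ge1$. There is a function $\eta_K$, depending only on $d,\Lambda,\beta,K$, with $\eta_K(\delta)\to0$ as $\delta\to0$, for which the following holds. If \eqref{e:rates}--\eqref{e:stream} are satisfied, $R\ge1$ is an integer, and
\begin{equation}\label{e:K}
R^{-d}\sum_{B_{R+1}(x)}\Psi_\beta(H)\le K,
\end{equation}
then $P_x(\tau_{B_R(x)}\le\delta R^2)\le\eta_K(\delta)$ for all $\delta>0$.
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By the ergodic theorem, $K_0=\sup_{N\ge1}N^{-d}\sum_{B_N}\Psi_\beta(H)$ is almost surely finite. Proposition~\ref{p:exit} with $x=0$ and $R=\lceil N\sqrt t\rceil$ shows that $X_t/\sqrt t$ is tight for $t\ge1$. So the quenched CLT holds by Lemma~\ref{l:tight}.

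Fix $\eps,\delta\in(0,\frac14)$ and let $n\ge1/\eps$. For $x\in\ZZ^d$ put $R=\lceil\eps\max\{n,|x|_\infty\}\rceil$. Then \eqref{e:K} holds with $K=C\eps^{-d}K_0$, which does not depend on $x$ or $n$. Applying Proposition~\ref{p:exit} to the reversed walk, we get
\[
P_x^*\big(X_{\delta n^2}\notin B_R(x)\big)\le\eta_K(\delta/\eps^2).
\]
Since $(1+|z|)|\nabla g(z)|$ is bounded, we have $|g(y/n)-g(x/n)|\le C\eps$ for $y\in B_R(x)$. Now \eqref{e:short} with $t=1$ and $s=\delta$ gives
\[
\limsup_{n\to\infty}\ \sup_x\big|n^dp_{n^2}(0,x)-g(x/n)\big|\le\|g_{1-\delta}-g\|_\infty+C\eps+C\eta_K(\delta/\eps^2).
\]
We let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\subsection{The flux of the Green function}

In proving Proposition~\ref{p:exit} we may take $x=0$. Let $\tau=\tau_{B_R}$ and let $T$ be an independent exponential time with mean $\delta R^2$. Let $\pi$ be the law of $X_{\tau\wedge T}$ under $P_0$, and
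\[
G(y)=E_0\int_0^{\tau\wedge T}\one_{\{X_t=y\}}\dd t.
\]
Then $G$ vanishes outside $B_R$, and
\begin{equation}\label{e:basic}
\sum_yG(y)\le\delta R^2,\qquad P_0(\tau\le\delta R^2)\le e\,P_0(\tau<T)=e\,\pi(\ZZ^d\setminus B_R).
\end{equation}
The walk leaves $B_R$ through one of $2d$ faces. They are all treated alike, so we only estimate $\pi\{y_1=R+1\}$.

\begin{lemma}[\bf Energy and flux]\label{l:flux}
For every $t>0$ we have $\|\nabla(G\wedge t)\|_2^2\le t$. For every $r\in\{0,\dots,R\}$,
\begin{equation}\label{e:flux}
\pi\{y_1=R+1\}\le C\sum_{y:\,y_1=r}H(y)\max_{z\sim y}|G(y)-G(z)|.
\end{equation}
\end{lemma}

\begin{proof}
Dynkin's formula gives $L^*G=\pi-\one_{\{0\}}$. Let $f=G\wedge t$. Where $G\ge t$ we have $L^*f\le0$, and where $G<t$ we have $L^*f\le L^*G$. Thus $\pi-L^*f\ge0$. Its total mass is $1$, because $\sum L^*f=0$. By \eqref{e:energy},
\[
\|\nabla f\|_2^2\le-\sum fL^*f\le\sum f(\pi-L^*f)\le t.
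\]

Next we sum $L^*G$ over $\{y_1>r\}$. With $y'=y+e_1$, this gives
\begin{align*}
\pi\{y_1>r\}&=\sum_{y_1=r}\big(c(y,y')G(y)-c(y',y)G(y')\big)\\
&=\sum_{y_1=r}c(y',y)\big(G(y)-G(y')\big)+2\sum_{y_1=r}b(y,y')G(y).
\end{align*}
Since $h_{11}=0$, we may use \eqref{e:stream} and sum by parts inside the hyperplane:
\[
\sum_{y_1=r}b(y,y')G(y)=\sum_{y_1=r}\ \sum_{j=2}^dh_{1j}(y)\big(G(y)-G(y+e_j)\big).
\]
This proves \eqref{e:flux}.
\end{proof}

\subsection{Slicing and the proof of Proposition~\ref{p:exit}}

We will use the following inequalities on hyperplanes. If $f\ge0$ is a function on $\ZZ^m$ which vanishes outside $[-R,R]^m$, then for $t>0$,
\begin{equation}\label{e:sobolev}
\#\{f\ge t\}\le
\begin{cases}
CR^2\exp\big(-c_0t^2/\|\nabla f\|_2^2\big)&\text{if }m=2,\\[2pt]
C\big(\|\nabla f\|_2^2/t^2\big)^{m/(m-2)}&\text{if }m\ge3.
\end{cases}
\end{equation}
Here and below $c_0$ denotes a positive absolute constant. These are the inequalities of Trudinger \cite{Tr} and Sobolev for the multilinear interpolation of $f$. The latter has Dirichlet integral at most $C\|\nabla f\|_2^2$, and is at least $2^{-m}f(y)$ on the unit cube centered at $y$.

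\begin{proof}[Proof of Proposition~\ref{p:exit}]
We normalize by setting
\[
W=R^{d-2}G,\qquad Df(y)=R\max_{z\sim y}|f(y)-f(z)|,\qquad \langle f\rangle_r=R^{-m}\sum_{y\in B_{R+1},\ y_1=r}f(y),
\]
and we write $\Av$ for the average over $r\in\{0,\dots,R\}$. For $j\in\ZZ$ let $W_j=\min\{(W-2^j)_+,2^j\}$, so that $W=\sum_jW_j$. By \eqref{e:flux}, for each $r$ we have $\pi\{y_1=R+1\}\le C\sum_j\langle H\,DW_j\rangle_r$. The left-hand side is also at most $1$. We may therefore truncate each term at $1$ before averaging, and obtain
\begin{equation}\label{e:tj}
\pi\{y_1=R+1\}\le C\sum_{j\in\ZZ}t_j,\qquad t_j:=\Av\min\{1,\langle H\,DW_j\rangle_r\}.
\end{equation}

Let $A_j=\{DW_j\ne0\}$ and
\[
\mu_j(r)=\langle\one_{A_j}\rangle_r,\qquad \lambda_j(r)=2^{-j}\sum_{|r'-r|\le1}\big\langle(DW_j)^2+(DW_{j-1})^2\big\rangle_{r'}.
\]
Each point of $A_j$ belongs to $\{W>2^j\}$ or has a neighbor there. So Lemma~\ref{l:flux} and \eqref{e:basic} give
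\begin{equation}\label{e:averages}
\Av\lambda_j\le C,\qquad \Av\mu_j\le C\delta2^{-j}.
\end{equation}
On $\{W>2^j\}$ we have $W_{j-1}=2^{j-1}$. Applying \eqref{e:sobolev} to $W_{j-1}$ on the three hyperplanes $y_1=r'$ with $|r'-r|\le1$, we get
\begin{equation}\label{e:mu}
\mu_j\le C\exp(-c_02^j/\lambda_j)\quad\text{if }m=2,\qquad \mu_j\le C(2^{-j}\lambda_j)^{m/(m-2)}\quad\text{if }m\ge3.
\end{equation}

By \eqref{e:basic} and \eqref{e:tj}, it is enough to prove two claims, both uniformly in $R$ and in the rates:
\begin{enumerate}
\item[(a)] for each $J$, we have $\sum_{j\le J}t_j\to0$ as $\delta\to0$;
\item[(b)] $\sum_{j>J}t_j\to0$ as $J\to\infty$, uniformly also in $\delta$.
\end{enumerate}

\smallskip
\noindent\emph{Proof of (a).} The Cauchy--Schwarz inequality gives $t_j\le C2^{j/2}(\Av\langle H^2\one_{A_j}\rangle_r)^{1/2}$. Since $d\ge3$, \eqref{e:K} implies that $\Av\langle H^2\rangle_r\le K$, and that for $M\ge2$,
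\begin{equation}\label{e:UI}
\Av\langle H^2\one_{\{H>M\}}\rangle_r\le K\log^{-\beta}M.
\end{equation}
With \eqref{e:averages}, this yields
\[
t_j\le C2^{j/2}\min\Big\{K,\ \inf_{M\ge2}\big(M^2\delta2^{-j}+K\log^{-\beta}M\big)\Big\}^{1/2}.
\]
Claim (a) follows by dominated convergence.

\smallskip
\noindent\emph{Proof of (b) for $d=3$.} Since $\beta>1$, we can fix $\gamma\in(1/\beta,1)$. For $j\ge1$ we split $H$ at the height $M_j=\exp(2^{\gamma j})$. By \eqref{e:UI}, the part $H>M_j$ contributes at most $CK^{1/2}2^{(1-\beta\gamma)j/2}$ to $t_j$. For the other part,
\[
\langle H\one_{\{H\le M_j\}}DW_j\rangle_r\le M_j(2^j\lambda_j\mu_j)^{1/2}.
\]
By \eqref{e:averages}, the proportion of $r$ for which $\lambda_j(r)>j^2$ is at most $Cj^{-2}$. For the remaining $r$ we use \eqref{e:mu}. Altogether,
\[
t_j\le CK^{1/2}2^{(1-\beta\gamma)j/2}+Cj^{-2}+Cj2^{j/2}\exp\big(2^{\gamma j}-c_02^jj^{-2}\big).
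\]
The right-hand side is summable in $j$.

\smallskip
\noindent\emph{Proof of (b) for $d\ge4$.} For $i\ge0$ let $E_i=\{2^i\le H<2^{i+1}\}$ and $\alpha_i=2^{im}\Av\langle\one_{E_i}\rangle_r$. Then \eqref{e:K} gives
\begin{equation}\label{e:alpha}
\sum_{i\ge0}(1+i)^\beta\alpha_i\le CK.
\end{equation}
Put $Y_{ij}(r)=\langle H\one_{E_i}DW_j\rangle_r$ and $z_{ij}=2^{j-i(m-2)}$. We apply the Cauchy--Schwarz inequality in two ways. Using the size of $E_i$ and \eqref{e:averages}, we get
\[
\Av Y_{ij}\le C2^i(2^{-im}\alpha_i)^{1/2}2^{j/2}=C(\alpha_iz_{ij})^{1/2}.
\]
Using the size of $A_j$ and \eqref{e:mu}, we get for each $r$
\[
Y_{ij}\le C2^i(2^j\lambda_j\mu_j)^{1/2}\le C\Big(z_{ij}^{-1/(m-1)}\lambda_j\Big)^{(m-1)/(m-2)}.
\]
The outer exponent exceeds $1$, and hence $\min\{1,Y_{ij}\}\le Cz_{ij}^{-1/(m-1)}\lambda_j$. Therefore
\[
t_j\le C\sum_{i\ge0}\min\Big\{(\alpha_iz_{ij})^{1/2},\ z_{ij}^{-1/(m-1)}\Big\}.
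\]
For fixed $i$, the first entry of the minimum increases geometrically in $j$ and the second decreases geometrically. As functions of $z_{ij}$ they cross at the value $\alpha_i^{1/(m+1)}$. So the sum of the minimum over all $j$ is at most $C\alpha_i^{1/d}$. For any $I\ge1$ it follows that
\[
\sum_{j>J}t_j\le C\sum_{i<I}2^{(i(m-2)-J)/(m-1)}+C\sum_{i\ge I}\alpha_i^{1/d}.
\]
By H\"older's inequality and \eqref{e:alpha},
\[
\sum_{i\ge I}\alpha_i^{1/d}\le CK^{1/d}\Big(\sum_{i\ge I}(1+i)^{-\beta/(d-1)}\Big)^{(d-1)/d}.
\]
This tends to zero as $I\to\infty$, because $\beta>d-1$. We choose first $I$ and then $J$ large to obtain (b).
\end{proof}

\begin{remark}[\bf The Manhattan lattice]\label{r:manhattan}
Give each line of $\ZZ^d$ parallel to $e_i$ an independent fair sign $\xi_i$, and let $b(x,x+e_i)=\xi_i(x)$ and $c=1+b$. The walk can then move along each line in one direction only. For $d\ge4$, the decaying solution of the lattice equation $\Delta\Gamma=\one_{\{0\}}$ on $\ZZ^{d-1}$ has its gradient in $\ell^2$. For $j\ne i$, let $f_{ij}$ be the convolution of $\xi_i$ with $\Gamma(\cdot+e_j)-\Gamma$ in the variables other than $x_i$. Then $h_{ij}=f_{ij}-f_{ji}$ is a stream tensor, and it has all moments by Khintchine's inequality. So Theorem~\ref{t:main} applies.
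\end{remark}

\section{The local limit theorem in two dimensions}\label{sec:plane}

In this section $d=2$. The following lemma adapts \cite[Section 6]{SVZ} to the lattice. Its constants do not involve the stream tensor, and it applies equally to $L^*$.

\begin{lemma}[\bf A logarithmic modulus of continuity]\label{l:modulus}
Assume \eqref{e:rates}. Let $f:\ZZ^2\to\RR$, $x\in\ZZ^2$, $\eps\in(0,\frac1{16})$, and $n\ge1/\eps$. Then
\begin{equation}\label{e:modulus}
\osc_{B_{\eps n}(x)}f\le\frac{C\|\nabla f\|_{\ell^2(B_n(x))}}{\sqrt{|\log\eps|}}+C\eps n^2\|Lf\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
For an integer $r\ge1$, the set $\partial B_r(x)=\{|y-x|_\infty=r\}$ is a cycle with $8r$ edges. By \eqref{e:exit}, a walk started in $B_r(x)$ hits it in mean time at most $Cr^2$. Dynkin's formula therefore gives the approximate maximum principle
\begin{equation}\label{e:maxprin}
\osc_{B_r(x)}f\le\osc_{\partial B_r(x)}f+Cr^2\|Lf\|_\infty.
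\end{equation}
The cycles are disjoint, so the Cauchy--Schwarz inequality on each of them yields
\[
\sum_{\eps n\le r\le\sqrt\eps n}\frac1{8r}\Big(\osc_{\partial B_r(x)}f\Big)^2\le\|\nabla f\|^2_{\ell^2(B_n(x))}.
\]
The sum of $1/r$ over this range is at least $\frac14|\log\eps|$. We choose the $r$ in this range with the smallest oscillation on $\partial B_r(x)$, and use \eqref{e:maxprin}.
\end{proof}

We combine this with an elementary bound. If $\varphi$ is a Lipschitz function on $\RR^2$, then comparing $x$ with the best point of $B_{\eps n}(x)$ gives
\begin{equation}\label{e:interp}
|f(x)-\varphi(x/n)|\le\osc_{B_{\eps n}(x)}f+C\eps\|\nabla\varphi\|_\infty+\frac C\eps\Big(n^{-2}\sum_{y\in B_n(x)}|f(y)-\varphi(y/n)|^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
(i) We have no useful bound on $\partial_tp_t$, so we average in time. Fix $\delta\in(0,1)$ and let
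\[
f_n(x)=\frac1\delta\int_1^{1+\delta}n^2p_{n^2t}(0,x)\dd t,\qquad \varphi=\frac1\delta\int_1^{1+\delta}g_t\dd t.
\]
Then $L^*f_n=\delta^{-1}\big(p_{n^2(1+\delta)}(0,\cdot)-p_{n^2}(0,\cdot)\big)$, and \eqref{e:nash} gives
\[
n^2\|L^*f_n\|_\infty\le C/\delta,\qquad \|\nabla f_n\|_2^2\le\frac{n^2}\delta\int_{n^2}^\infty\|\nabla p_s(0,\cdot)\|_2^2\dd s\le C/\delta.
\]
By \eqref{e:L2} and bounded convergence, $n^{-2}\sum_y|f_n(y)-\varphi(y/n)|^2\to0$. We apply \eqref{e:modulus} for the reversed walk together with \eqref{e:interp}. Letting $n\to\infty$ and then $\eps\to0$, we obtain
\begin{equation}\label{e:avgconv}
\sup_x|f_n(x)-\varphi(x/n)|\to0.
\end{equation}

It remains to remove the average. We use \eqref{e:short} with $s=\frac12$, at the two times $1$ and $t\in[1,1+\delta]$. Since the rates do not depend on time, the same expectation appears in both cases. Subtracting, we find
\[
\limsup_{n\to\infty}\ \sup_x\,n^2|p_{n^2t}(0,x)-p_{n^2}(0,x)|\le\|g_{t-1/2}-g_{1/2}\|_\infty\le C\delta.
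\]
These suprema are bounded by \eqref{e:nash}, so Fatou's lemma allows us to average over $t$. Using \eqref{e:avgconv} and $\|\varphi-g\|_\infty\le C\delta$, we conclude that
\[
\limsup_{n\to\infty}\ \sup_x|n^2p_{n^2}(0,x)-g(x/n)|\le C\delta.
\]
Since $\delta$ is arbitrary, \eqref{e:LLT} follows.

(ii) By (i) and Lemma~\ref{l:tight}, we only need tightness. As for planar conductance models \cite{BB,Bi}, it comes from uniform sublinearity of $\chi$. Take $f=\Phi_i/n$ and $\varphi(z)=z_i$ for $i=1,2$. Then $Lf=0$, and by the ergodic theorem $\|\nabla f\|_{\ell^2(B_{2n})}$ is almost surely bounded in $n$. By \eqref{e:sublinear}, the last term of \eqref{e:interp} tends to zero uniformly in $x\in B_n$. Letting $n\to\infty$ and then $\eps\to0$ in \eqref{e:modulus} and \eqref{e:interp}, we get $\max_{B_n}|\chi|=o(n)$.

Hence $|x|\le2|\Phi(x)|$ for all but finitely many $x$. The laws of $\Phi(X_t)/\sqrt t$ converge by Theorem~\ref{t:toth}, and so $X_t/\sqrt t$ is tight for $t\ge1$.
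\end{proof}

\end{document}
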